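\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{Galois groups of random palindromic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a monic palindromic polynomial of degree $2n$ whose free coefficients are drawn independently from a fixed nondegenerate law on $\ZZ$ with a finite moment of some order greater than $1$. We prove unconditionally that, with probability tending to $1$, $f$ is irreducible and its Galois group is the full hyperoctahedral group. This settles two problems left open by the work of Hokken and Koukoulopoulos. The proof combines the anatomy of palindromic polynomials over finite fields with a counting theorem over $\ZZ$: there are only $\exp(o(d))$ integer polynomials of degree at most $d$ and Mahler measure $o(d^{1/2})$.
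\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Random palindromic polynomials}

A polynomial is called \emph{palindromic}, or reciprocal, if its sequence of coefficients reads the same in both directions. A monic palindromic polynomial of degree $2n$ has the form
\begin{equation}\label{eq:f}
 f(X)=X^n\Big(a_0+\sum_{j=1}^{n}a_j(X^j+X^{-j})\Big),\qquad a_n=1.
\end{equation}
If $f\in\ZZ[X]$ is separable then its roots fall into $n$ pairs $\{\alpha,\alpha^{-1}\}$, so $\Gal(f)$ is a subgroup of the hyperoctahedral group $C_2\wr S_n$.

Suppose that $a_0,\dots,a_{n-1}$ are chosen independently from a fixed law and that $n\to\infty$. One expects $f$ to be irreducible, as in the conjecture of Odlyzko and Poonen for polynomials without symmetry, and $\Gal(f)$ to be as large as possible. To our knowledge the best results are those of Hokken and Koukoulopoulos \cite{HK}, of which the following is typical.

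\begin{theorem}[Hokken--Koukoulopoulos]
Let $a_0,\dots,a_{n-1}$ be independent and uniform on a fixed set of at least $35$ consecutive integers. With probability tending to $1$, $f$ is irreducible and $\Gal(f)$ is either $C_2\wr S_n$ or one of two specified subgroups of index $2$.
\end{theorem}

Their method applies to any law which is close enough to uniform modulo four primes. It leaves two problems open. The first is irreducibility for other laws, including the basic cases of coefficients $\pm1$ and coefficients $0,1$. There, palindromic divisors were excluded only up to degree about $n^{1/10}$. The second is to decide, for even one law, which of the three groups is the typical one. We solve both problems.

\begin{theorem}\label{t:main}
Let $\mu$ be a probability measure on $\ZZ$ which is not a point mass and which has a finite moment of some order $s>1$. Let $a_0,\dots,a_{n-1}$ be independent with law $\mu$. With probability tending to $1$ as $n\to\infty$, the polynomial \eqref{eq:f} is irreducible and $\Gal(f)=C_2\wr S_n$.
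\end{theorem}

We do not give a rate of convergence in Theorem~\ref{t:main}. For irreducibility alone we get the optimal rate, and the laws may vary with $j$ and $n$.

\begin{theorem}\label{t:irred}
Let $0<\eps,\tau<1/2$ and let $n$ be large in terms of $\eps$ and $\tau$. Let $a_0,\dots,a_{n-1}$ be independent random integers such that $|a_j|\le n^{1/2-\eps}$ and $\max_x\Prob(a_j=x)\le1-\tau$.
\begin{enumerate}[(1)]
\item With probability at least $1-\exp(-c\tau n/(\log n)^4)$, where $c>0$ is absolute, $f$ has at most one noncyclotomic irreducible factor, counted with multiplicity.
\item The probability that $f$ is reducible is $O_\tau(n^{-1/2})$.
\end{enumerate}
\end{theorem}

The exponent in (2) cannot be improved: if the $a_j$ are uniform on $\{-1,0,1\}$ then $\Prob(f(1)=0)\asymp n^{-1/2}$. Our proof of (1) also covers polynomials with conjugate-reflective symmetry over an imaginary quadratic field (Proposition~\ref{p:two-factors}).

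\subsection{Relation to polynomials with independent coefficients}

More is known when no symmetry is imposed. After early work of Konyagin \cite{Kon}, Breuillard and Varj\'u \cite{BV} proved, under the Riemann hypothesis for Dedekind zeta functions, that a random polynomial with nonzero constant term is usually irreducible with alternating or symmetric Galois group. Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK} proved this unconditionally for many laws. Recently Kogler \cite{Kog} proved the Odlyzko--Poonen conjecture for coefficients $0,1$, and Blachar, Breuillard and Kozma \cite{BBK} excluded the alternating group for finitely supported laws with R\'enyi entropy greater than $12$.

Kogler's argument starts from a factorization $f=AB$ and compares $f$ with the polynomial obtained by reversing the coefficients of $B$. In our setting the factors to be excluded are themselves palindromic, so reversal returns $f$ and gives no information. The method of \cite{BKK,HK} needs equidistribution to moduli of half the degree at four primes simultaneously, and a law with two atoms has too little entropy for that. Our proof uses neither reversal nor moduli of large degree.

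\subsection{Anatomy over finite fields and over the integers}

One step of the proof draws on the work of Eberhard and Garzoni \cite{EG} on derangements in finite classical groups. They show that a conjugacy class avoids a maximal subgroup by studying the \emph{anatomy} of a palindromic polynomial, that is, the statistics of its factorization. Reducible, imprimitive and extension field subgroups each force an unusual factorization, and the polynomials admitting one are then counted. We treat one family of subgroups of $C_2\wr S_n$ in a similar way. Systems of small blocks are excluded by the anatomy of $f$ modulo a prime, which describes a Frobenius class in $\Gal(f)$. Intransitivity forces $f$ to factorize over $\QQ$, and a system of large blocks forces it to factorize over a number field of relatively small degree.

For the last two cases our approach resembles the multiplication table argument of \cite[Proposition~2.4]{EG}, a method which goes back to Erd\H os. There an additive statistic, the number of irreducible factors, is shared between two divisors, and a Poisson-type estimate bounds the number of divisors with a given share. Over $\ZZ$ we use as additive statistic the logarithm of the Mahler measure $M$. The following theorem takes the place of the Poisson-type estimate and is the main new ingredient.

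\begin{theorem}\label{t:count}
Let $L$ be a number field of degree $k$, let $d\ge1$ be an integer, and let $1\le T\le d^{1/2}$. The number of $B\in\OO_L[X]$ of degree at most $d$ such that
\[
 M(B^\sigma)\ge1\quad\text{for all }\sigma\colon L\to\CC,\qquad\text{and}\qquad\prod_\sigma M(B^\sigma)\le T^k,
\]
is at most
\[
 \exp\left(\frac{Ckd}{\log(2d/T^2)}\right),
\]
where $C$ is an absolute constant.
\end{theorem}

The condition $M(B^\sigma)\ge1$ is automatic if $B$ is monic, or if $L=\QQ$ and $B\neq0$. For $L=\QQ$, Dubickas and Konyagin \cite{DK} obtained the bound $T^{(1+o(1))d}$ for $T\ge1.33$. On the other hand, every nonzero polynomial with coefficients $0,1$ and degree less than $\lfloor T^2\rfloor$ has measure at most $T$. Thus the count over $\ZZ$ is $\exp(o(d))$ if and only if $T=o(d^{1/2})$.

If $f$ has bounded coefficients then $M(f)\ll n^{1/2}$, so in any factorization one factor has measure $O(n^{1/4})$. This is well below the threshold, and a union bound over the possible factors becomes affordable.

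To prove Theorem~\ref{t:count} we write $B$, up to a factor with few possibilities, as a quotient of two bounded holomorphic functions. The use of such quotients to study power series with integer coefficients is classical; see Salem \cite{Sal} and Cantor \cite{Can}. We then show by a martingale argument that most coefficients of $B$ can be guessed from the earlier ones.

\subsection{Notation}

\begin{itemize}[label=$\diamond$]
\item For a polynomial or power series $u$, $[X^j]u$ is the coefficient of $X^j$ and $\|u\|$ is the $\ell^2$ norm of the coefficients. If $u$ is holomorphic in the open unit disc then $\|u\|\le\sup_{|z|<1}|u(z)|$.
\item The Mahler measure of $B=c\prod_i(X-\alpha_i)$ is $M(B)=|c|\prod_i\max(1,|\alpha_i|)$. It is multiplicative, and $M(B)\le\|B\|$ by Landau's inequality.
\item $\OO_L$ and $\Delta_L$ are the ring of integers and the discriminant of $L$. Sums and products over $\sigma$ run over all $[L:\QQ]$ embeddings of $L$ in $\CC$.
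\item We write $e(t)=e^{2\pi it}$. The notation $x\ll y$ means $x=O(y)$, and $c$ denotes a positive absolute constant when it appears in an estimate.
\end{itemize}

\section{Polynomials of small Mahler measure}

In this section we prove Theorem~\ref{t:count}.

\subsection{Outer parts}

Let $\mathcal F(d)$ be the set of polynomials $F=\prod_{i=1}^d(1-\beta_iX)$ with $\beta_i\in\CC$ and $|\beta_i|\le1$. Such an $F$ has no zeros in the open unit disc, where
\[
 \log F=-\sum_{j\ge1}\frac{p_j}{j}X^j,\qquad p_j=\sum_{i=1}^d\beta_i^j.
\]
We need the following standard entropy estimate.

\begin{fact}[{\cite[Theorem~2.7.5]{VW}}]\label{f:monotone}
For every $\eta>0$, the set of nondecreasing functions $[0,1]\to[0,1]$ can be covered by $\exp(O(1/\eta))$ balls of radius $\eta$ in $L^2[0,1]$.
\end{fact}

\begin{lemma}\label{l:cells}
For every $\lambda>0$ there is a partition of $\mathcal F(d)$ into $\exp(O(d/\lambda))$ cells such that $\|\log F-\log\tilde F\|\le\lambda$ whenever $F$ and $\tilde F$ lie in the same cell.
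\end{lemma}

\begin{proof}
If $|\beta|\le1$ there is a probability measure $\nu_\beta$ on $[0,1)$ such that $\int e(jt)\,d\nu_\beta(t)=\beta^j$ for all $j\ge1$. It is given by the Poisson kernel if $|\beta|<1$ and is a point mass if $|\beta|=1$. Given $F\in\mathcal F(d)$, let $\nu=\sum_i\nu_{\beta_i}$ and $G_F(\theta)=\nu([0,\theta])$. Then $G_F$ is nondecreasing with values in $[0,d]$, and for $j\ge1$
\[
 \int_0^1G_F(\theta)e(j\theta)\,d\theta=\int\frac{1-e(jt)}{2\pi ij}\,d\nu(t)=\frac{d-p_j}{2\pi ij}.
\]
Bessel's inequality gives $\|\log F-\log\tilde F\|\le2\pi\|G_F-G_{\tilde F}\|_{L^2}$. Now apply Fact~\ref{f:monotone} to the functions $G_F/d$ with $\eta=\lambda/(4\pi d)$.
\end{proof}

Let $B\in\CC[X]$ be nonzero of degree at most $d$. Its \emph{outer part} is
\[
 F_B=\prod_{|\alpha|<1}(1-\bar\alpha X)\prod_{|\alpha|\ge1}(1-X/\alpha)\in\mathcal F(d),
\]
where $\alpha$ runs over the roots of $B$ with multiplicity. The quotient $B/F_B$ is a constant of modulus $M(B)$ times $\prod_{|\alpha|<1}(X-\alpha)/(1-\bar\alpha X)$. Hence
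\begin{equation}\label{eq:blaschke}
 |B(z)/F_B(z)|\le M(B)\qquad(|z|<1).
\end{equation}
The next lemma, a form of Nevanlinna's factorization, allows us to replace $F_B$ by any other member of its cell.

\begin{lemma}\label{l:quotient}
Suppose $F\in\mathcal F(d)$ and $\|\log F_B-\log F\|\le\lambda$. Then $B=Fu/v$ for some power series $u,v$ such that
\[
 v(0)=1,\qquad\|u\|\le e^{\lambda/2}M(B),\qquad\|v\|\le e^{\lambda/2}.
\]
\end{lemma}

\begin{proof}
Let $\Psi=\log F_B-\log F$. Since $\Psi(0)=0$ and $\|\Psi\|\le\lambda$, the real part of $\Psi$ is the Poisson integral of a real function $\psi$ on the circle with mean zero and $L^2$ norm at most $\lambda$. The mean $w$ of $\psi^+=\max(\psi,0)$ is half that of $|\psi|$, so $w\le\lambda/2$.

Let $\Phi$ be the holomorphic function in the disc whose real part is the Poisson integral of $\psi^+$ and such that $\Phi(0)=w$. Then $\operatorname{Re}\Phi\ge\max(0,\operatorname{Re}\Psi)$. Put
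\[
 v=e^{w-\Phi},\qquad u=(B/F_B)\,e^{w+\Psi-\Phi}.
\]
Then $B=Fu/v$ and $v(0)=1$. In the disc $|v|\le e^w$, and $|u|\le e^wM(B)$ by \eqref{eq:blaschke}.
\end{proof}

\subsection{Predicting the coefficients}

The point of the following proposition is that the bound depends neither on $F$ nor on the degree.

\begin{proposition}\label{p:predict}
Fix $F\in\CC[[X]]$ with $F(0)=1$. Let $B=\sum_jb_jX^j$ be a random polynomial taking finitely many values, each of the form $Fu/v$ with $v(0)=1$, $\|u\|\le U$ and $\|v\|\le V$. Let $\hat b_j=\EE[b_j\mid b_0,\dots,b_{j-1}]$. Then
\[
 \sum_{j\ge0}\EE|b_j-\hat b_j|^2\le4U^2V^2.
\]
\end{proposition}

\begin{proof}
Choose one pair $(u,v)$ for each value of $B$, so that $u$ and $v$ become random elements of $\ell^2$. Define
\[
 \Delta_ju=\EE[u\mid b_0,\dots,b_j]-\EE[u\mid b_0,\dots,b_{j-1}],
\]
and likewise $\Delta_jv$. Martingale differences are orthogonal, so
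\begin{equation}\label{eq:orth}
 \sum_j\EE\|\Delta_ju\|^2\le U^2,\qquad\sum_j\EE\|\Delta_jv\|^2\le V^2.
\end{equation}

Now condition on $b_0,\dots,b_{j-1}$, and fix one value $\tilde B=F\tilde u/\tilde v$ of $B$ having these initial coefficients. We have
\[
 u\tilde v-\tilde uv=\frac{v\tilde v}{F}\,(B-\tilde B).
\]
The first factor on the right has constant term $1$ and the second is divisible by $X^j$. Therefore
\[
 b_j-\tilde b_j=[X^j](u\tilde v-\tilde uv).
\]
The right side is a fixed linear function of $(u,v)$. Taking its expectation given $b_0,\dots,b_j$, and subtracting its expectation given $b_0,\dots,b_{j-1}$, we obtain
\[
 b_j-\hat b_j=[X^j](\tilde v\,\Delta_ju-\tilde u\,\Delta_jv).
\]
By Cauchy--Schwarz, $|b_j-\hat b_j|^2\le2V^2\|\Delta_ju\|^2+2U^2\|\Delta_jv\|^2$. Take expectations, sum over $j$, and use \eqref{eq:orth}.
\end{proof}

\subsection{The count}

\begin{proof}[Proof of Theorem~\ref{t:count}]
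Put $\lambda=\frac14\log(2d/T^2)$, so that $0<\lambda\le\frac14\log(2d)$. We must prove the bound $\exp(O(kd/\lambda))$.

For each polynomial $B$ to be counted and each $\sigma$, record the integer $m_\sigma=\lfloor\log_2M(B^\sigma)\rfloor$ and the cell of Lemma~\ref{l:cells} containing the outer part of $B^\sigma$. The $m_\sigma$ are nonnegative with sum at most $k\log_2T$, so there are at most $(2T)^k$ choices for them. The number of possible records is thus at most $(2T)^k\exp(O(kd/\lambda))=\exp(O(kd/\lambda))$. It suffices to bound in the same way the size of any nonempty finite set $\mathcal B$ of polynomials having the same record.

Define a Euclidean norm on the $k$-dimensional real space $L\otimes\RR$ by
\[
 |x|_*^2=\frac{T^2}{k}\sum_\sigma4^{-m_\sigma}|x^\sigma|^2.
\]
If $0\ne x\in\OO_L$ then $\prod_\sigma|x^\sigma|\ge1$, while $\prod_\sigma2^{m_\sigma}\le T^k$, so $|x|_*\ge1$ by the inequality of arithmetic and geometric means. Comparing volumes of balls, we get
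\begin{equation}\label{eq:packing}
 |\{x\in\OO_L:|x|_*^2<m+1\}|\le(2\sqrt{m+1}+1)^k\le4^{km}\qquad(m\ge1).
\end{equation}

Let $B=\sum_{j=0}^db_jX^j$ be uniformly random in $\mathcal B$ and let $\hat b_j=\EE[b_j\mid b_0,\dots,b_{j-1}]\in L\otimes\RR$. By Lemma~\ref{l:quotient}, Proposition~\ref{p:predict} applies to $B^\sigma$ with $U=2^{m_\sigma+1}e^{\lambda/2}$ and $V=e^{\lambda/2}$, taking for $F$ a fixed member of the recorded cell. Since $\sigma$ is injective on $L$, conditioning on the initial coefficients of $B^\sigma$ is the same as conditioning on those of $B$. Summing over $\sigma$ gives
\[
 \sum_{j=0}^d\EE|b_j-\hat b_j|_*^2\le16T^2e^{2\lambda}.
\]
Let $c_j$ be a point of $\OO_L$ nearest to $\hat b_j$, with ties broken by a fixed rule, and let $y_j=b_j-c_j$. Then $|y_j|_*\le2|b_j-\hat b_j|_*$. By Markov's inequality, at least half the elements of $\mathcal B$ satisfy
\begin{equation}\label{eq:errors}
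 \sum_{j=0}^d|y_j|_*^2\le S,\qquad\text{where }S=128T^2e^{2\lambda}=256de^{-2\lambda}.
\end{equation}

As $c_j$ is a function of $b_0,\dots,b_{j-1}$, the sequence $(y_0,\dots,y_d)$ determines $B$. It remains to count the solutions of \eqref{eq:errors} in $\OO_L^{d+1}$. Let $t=k(\lambda+\log4)$. By \eqref{eq:packing},
\[
 \sum_{y\in\OO_L}e^{-t|y|_*^2}\le1+\sum_{m\ge1}e^{-k\lambda m}\le1+1/\lambda.
\]
The number of solutions is therefore at most $e^{tS}(1+1/\lambda)^{d+1}$, and so
\[
 \log|\mathcal B|\le\log2+256kd(\lambda+\log4)e^{-2\lambda}+(d+1)/\lambda\ll kd/\lambda.\qedhere
\]
\end{proof}

\begin{remark}
Theorem~\ref{t:count} has a consequence which involves no probabilistic model. Let $n^{1/3}\le T=o(n^{1/2})$. Then all but $\exp(o(n))$ of the nonzero $f\in\ZZ[X]$ with $\deg f\le n$ and $M(f)\le n^{2/3}$ have an irreducible factor in $\ZZ[X]$ of measure greater than $T$. Indeed, write an exceptional $f$ as a product of as few integer polynomials of measure at most $T$ as possible. The product of any two of them has measure greater than $T$, so there are at most three.
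\end{remark}

\section{Anatomy modulo primes}\label{s:anatomy}

In this section $a_0,\dots,a_{n-1}$ are independent with a fixed law $\mu$ which is not a point mass, and $n\to\infty$. Fix distinct $x_1,x_2$ in the support of $\mu$ and put $\tau=\min(\mu(x_1),\mu(x_2))$. Call a prime \emph{good} if it does not divide $2(x_1-x_2)$. Every residue class modulo a good prime has measure at most $1-\tau$.

As in \cite{EG,HK}, we write $f(X)=X^ng(X+1/X)$. Explicitly,
\[
 g=a_0+\sum_{j=1}^na_jD_j,
\]
where $D_j\in\ZZ[Y]$ is defined for $j\in\ZZ$ by $D_j(X+1/X)=X^j+X^{-j}$. Thus $D_0=2$, and $D_j$ is monic of degree $j$ for $j\ge1$. We denote the reduction of $g$ modulo $p$ by $g_p$. Irreducible polynomials over $\FF_p$ are taken to be monic.

\subsection{Equidistribution}

We need equidistribution only to moduli of small degree. Fourier bounds of this kind are standard; compare \cite{BKK,HK}.

\begin{lemma}\label{l:equi}
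Let $Q>1$ be an integer whose prime factors are all good. There is $\rho=\rho(Q,\mu)\in(0,1)$ such that, for every monic $P\in\ZZ[Y]$ of degree $d\ge1$ and every $r\in\ZZ[Y]$,
\[
 \left|\Prob\big(g\equiv r\bmod(Q,P)\big)-Q^{-d}\right|\le\rho^{\lfloor(n-1)/(2d)\rfloor}.
\]
\end{lemma}

\begin{proof}
Since $x_1-x_2$ is prime to $Q$, there is $\rho\in(0,1)$ such that $|\EE\,e(za_1/Q)|\le\rho$ for all nonzero $z\in\ZZ/Q\ZZ$. Let $A=\ZZ[Y]/(Q,P)$. Every nontrivial additive character of $A$ has the form $e(\xi(\cdot)/Q)$ for a nonzero linear map $\xi\colon A\to\ZZ/Q\ZZ$. Put $z_j=\xi(D_j)$. As $Q$ is odd, $D_0,\dots,D_{d-1}$ is a basis of $A$, so the $z_j$ are not all zero.

Write $P(X+1/X)=\sum_{|i|\le d}c_iX^i$, where $c_i=c_{-i}$ and $c_{\pm d}=1$. Then $PD_j=\sum_ic_iD_{j+i}$, so $\sum_ic_iz_{j+i}=0$ for all $j\in\ZZ$. This recurrence can be run in both directions, so no $2d$ consecutive $z_j$ vanish. Hence
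\[
 |\EE\,e(\xi(g)/Q)|\le\prod_{j=1}^{n-1}|\EE\,e(z_ja_j/Q)|\le\rho^{\lfloor(n-1)/(2d)\rfloor},
\]
and the lemma follows by Fourier inversion.
\end{proof}

In particular, for a fixed good prime $p$ we have
\begin{equation}\label{eq:divides}
 \Prob(P\mid g_p)=(1+o(1))\,p^{-\deg P}
\end{equation}
uniformly for monic $P\in\FF_p[Y]$ of degree at most $n^{1/3}$.

\subsection{Repeated factors}

Repeated factors of large degree are out of reach of \eqref{eq:divides}. For these we use the device of Poonen \cite{Poo}, which rests on the fact that $p$-th powers have derivative zero.

\begin{lemma}\label{l:squares}
Fix a good prime $p$ and an integer $m\ge0$. The probability that $h^2\mid g_p$ for some irreducible $h$ of degree greater than $m$ is at most $p^{-m}/(p-1)+o(1)$.
\end{lemma}

\begin{proof}
Let $r=\lfloor n^{1/4}\rfloor$. By \eqref{eq:divides}, the $h$ with $m<\deg h\le r$ contribute at most
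\[
 (1+o(1))\sum_{d>m}p^dp^{-2d}=p^{-m}/(p-1)+o(1).
\]

Consider now $\deg h>r$. In $\FF_p[Y]$ we have $D_{pj}=D_j^p$, so $g_p'=\sum_{p\nmid j}a_jD_j'$. The derivatives in this sum are nonzero and have distinct degrees, so $\Prob(g_p'=0)=o(1)$. Condition on the $a_j$ with $p\nmid j$, and assume $g_p'\ne0$. If $h^2\mid g_p$ then $h\mid g_p'$, which leaves at most $n$ candidates for $h$.

Fix a candidate and a root $\beta$ of it. The elements $1,D_1(\beta),\dots,D_{r-1}(\beta)$ are linearly independent over $\FF_p$. So are their $p$-th powers $1,D_p(\beta),\dots,D_{p(r-1)}(\beta)$. For large $n$ we have $pr<n$, and given all the other coefficients the equation $g_p(\beta)=0$ determines $a_0,a_p,\dots,a_{p(r-1)}$ modulo $p$. The candidates therefore contribute at most $n(1-\tau)^r=o(1)$.
\end{proof}

The next proposition will supply transpositions. The idea of searching through many primes for one with a single double root is taken from \cite{BBK}.

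\begin{proposition}\label{p:ramified}
Each of the following holds with probability $1-o(1)$.
\begin{enumerate}[(1)]
\item There are a good prime $p$ and an integer $t$ such that $p^2\nmid g(t)$ and $g_p=(Y-t)^2w$, where $w$ is square-free and $w(t)\ne0$.
\item There is a good prime $p$ such that $g_p$ is square-free, $p\mid g(2)$, $p^2\nmid g(2)$, and $p\nmid g(-2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a finite set $\Pi$ of good primes and an integer $m\ge1$. For each $p\in\Pi$ and each irreducible $h\in\FF_p[Y]$ of degree at most $m$, choose a monic lift $\tilde h\in\ZZ[Y]$. The ideals $(p^2,\tilde h^3)$ are pairwise comaximal. Apply Lemma~\ref{l:equi} with $Q=\prod_{p\in\Pi}p^2$ and with $P$ the product of all the $\tilde h^3$. By the Chinese remainder theorem, the residues of $g$ modulo these ideals are in the limit independent and uniform.

Let $E_p$ be the event that $p$ has the property in (1), except that $w$ is allowed to have repeated irreducible factors of degree greater than $m$. This event depends only on the residues belonging to $p$, so the $E_p$ are independent in the limit. For a given $t\in\{0,\dots,p-1\}$ write
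\[
 g\equiv c_0+c_1(Y-t)+c_2(Y-t)^2\bmod(p^2,(Y-t)^3).
\]
We require that $p$ divide $c_0$ exactly once, that $p\mid c_1$, and that $p\nmid c_2$. This has limiting probability $p^{-2}(1-1/p)^2$. We also require $h^2\nmid g_p$ for all the other $h$, which has limiting probability at least
\[
 \prod_{h\text{ irreducible}}(1-p^{-2\deg h})=1-1/p.
\]
Different values of $t$ give disjoint events, so $\lim\Prob(E_p)\ge p^{-1}(1-1/p)^3\ge1/(6p)$. By Lemma~\ref{l:squares}, the probability that (1) fails is at most
\[
 \prod_{p\in\Pi}\Big(1-\frac1{6p}\Big)+\sum_{p\in\Pi}p^{-m}+o(1).
\]
Since $\sum1/p$ diverges, this can be made arbitrarily small by choosing first $\Pi$ and then $m$.

For (2), weaken square-freeness in the same way. At $t=2$ we require that $p$ divide $c_0$ exactly once and that $p\nmid c_1$. At $t=-2$ we require $p\nmid c_0$. For the other $h$ we require $h^2\nmid g_p$. The limiting probability is at least $p^{-1}(1-1/p)^4\ge1/(6p)$, and the rest of the argument is unchanged.
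\end{proof}

\subsection{An isolated factor of prime degree}

From now on let $b_0=\lfloor(\log n)^5\rfloor$.

\begin{proposition}\label{p:isolated}
Fix a good prime $p$. With probability $1-o(1)$ there is a prime $\ell>b_0$ such that $g_p$ has an irreducible factor of degree $\ell$, and no other irreducible factor with degree in $\{\ell,2\ell,\dots,b_0\ell\}$.
\end{proposition}

\begin{proof}
Let $I$ be the set of irreducible $h\in\FF_p[Y]$ whose degree is a prime in $(b_0,n^{1/4}]$. There are $(p^\ell-p)/\ell$ irreducible polynomials of prime degree $\ell$, so by Mertens' theorem
\[
 H=\sum_{h\in I}p^{-\deg h}=\log\log n-\log\log\log n+O(1)\to\infty.
\]
Let $N$ be the number of $h\in I$ dividing $g_p$. By \eqref{eq:divides}, $\EE N=(1+o(1))H$ and $\EE N(N-1)\le(1+o(1))H^2$. Chebyshev's inequality gives $\Prob(N=0)=o(1)$.

Next consider pairs of distinct irreducible factors $h,h'$ of $g_p$ with $h\in I$ and $\deg h'=j\deg h$ for some $j\le b_0$. For large $n$ we have $\deg hh'\le n^{1/3}$. There are at most $p^d/d$ irreducible polynomials of degree $d$, so by \eqref{eq:divides} the expected number of such pairs is
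\[
 \ll\sum_{\ell>b_0}\sum_{j\le b_0}\frac1{j\ell^2}\ll\frac{\log b_0}{b_0}=o(1).\qedhere
\]
\end{proof}

\section{Irreducibility}

In this section we prove Theorem~\ref{t:irred}. It costs nothing to treat both kinds of symmetry considered in \cite{EG}. Let $K$ be $\QQ$ or an imaginary quadratic field, and let
\[
 f(X)=X^n\Big(a_0+\sum_{j=1}^n(a_jX^j+\bar a_jX^{-j})\Big),\qquad a_n=1.
\]
Here $a_0\in\ZZ$ and $a_1,\dots,a_{n-1}\in\OO_K$ are independent, and none of them takes any value with probability greater than $1-\tau$. For $K=\QQ$ this is \eqref{eq:f}. The monic factors of $f$ in $K[X]$ lie in $\OO_K[X]$. We call an irreducible factor \emph{cyclotomic} if its roots are roots of unity.

\subsection{Divisibility by a given polynomial}

We use the following weak form of Dobrowolski's theorem.

\begin{fact}[\cite{Dob}]\label{f:dob}
If $A\in\ZZ[X]$ is monic, irreducible, noncyclotomic and different from $X$, then $\log M(A)\gg(\log(2\deg A))^{-3}$.
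\end{fact}

Part (2) of the next lemma is the separation argument of \cite{Kon} and \cite{BV}, which is also used in \cite{Kog}.

\begin{lemma}\label{l:given}
Let $B\in\OO_K[X]$ be monic of degree $d$ and irreducible over $K$.
\begin{enumerate}[(1)]
\item $\Prob(B\mid f)\le e^{-\tau d/2}$.
\item If $B$ is noncyclotomic and $n$ exceeds an absolute constant, then
\[
 \Prob(B\mid f\text{ and }\|f\|\le n)\le\exp(-c\tau n/(\log n)^4).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $d\le2n$ and, since $f(0)=1$, that $B\ne X$.

(1) Let $m=\lceil d/2\rceil$. If two values of $f$ have the same $a_j$ for all $j\ge m$, their difference is a power of $X$ times a polynomial of degree at most $2m-2<d$. So, given these $a_j$, at most one choice of $a_0,\dots,a_{m-1}$ makes $f$ divisible by $B$. The probability is at most $(1-\tau)^m$.

(2) Let $\alpha$ be a root of $B$ and let $A$ be its minimal polynomial over $\QQ$, so $\deg A\le4n$. Call a prime $q$ \emph{exceptional} if $\QQ(\alpha^q)\ne\QQ(\alpha)$. If $q$ is exceptional and $m$ is prime to $q$ then $\QQ(\alpha^{mq})\ne\QQ(\alpha^m)$, for otherwise $\QQ(\alpha^q)$ would contain both $\alpha^m$ and $\alpha^q$, and hence $\alpha$. Thus $r$ exceptional primes give a strictly decreasing chain of $r+1$ subfields of $\QQ(\alpha)$, and so $2^r\le4n$.

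By this bound, Chebyshev's estimates and Fact~\ref{f:dob}, there is a nonexceptional prime $q\ll(\log n)^4$ such that $M(A)^q>4n^2$. Since $\QQ(\alpha^q)=\QQ(\alpha)$, the minimal polynomial of $\alpha^q$ over $\QQ$ has measure $M(A)^q$.

Condition on the $a_j$ with $q\nmid j$. Suppose that two distinct values of $f$ remain which are divisible by $B$ and have norm at most $n$. Their difference is a power of $X$ times $R(X^q)$, where $0\ne R\in\OO_K[X]$ and $\|R\|\le2n$. Then $R\bar R\in\ZZ[X]$ vanishes at $\alpha^q$ and has measure at most $4n^2$, a contradiction. At least $n/q$ indices $j\in[0,n-1]$ are divisible by $q$, so the probability is at most $(1-\tau)^{n/q}$.
\end{proof}

\subsection{Noncyclotomic factors}

\begin{proposition}\label{p:two-factors}
Let $0<\eps<1$ and let $n$ be large in terms of $\eps$ and $\tau$. The probability that $\|f\|\le n^{1-\eps}$ and $f$ has at least two noncyclotomic irreducible factors over $K$, counted with multiplicity, is at most $\exp(-c\tau n/(\log n)^4)$.
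\end{proposition}

\begin{proof}
On this event $M(f)\le n^{1-\eps}$. Monic polynomials have measure at least $1$, so $f$ has a monic noncyclotomic irreducible factor $B$ with
\[
 M(B)=M(\bar B)\le T=n^{(1-\eps)/2}.
\]
For $1\le d\le2n$ put $d^*=\max(d,\lceil n/(\log n)^4\rceil)$. Then $d^*/T^2\ge n^{\eps/2}$. By Theorem~\ref{t:count}, the number of possible $B$ of degree $d$ is at most $\exp(O(d^*/(\eps\log n)))$. By Lemma~\ref{l:given}, each contributes probability at most $\exp(-c\tau d^*)$. For large $n$ the total is at most
\[
 \sum_{d=1}^{2n}\exp(-c\tau d^*/2)\le2n\exp\big(-c\tau n/(2(\log n)^4)\big),
\]
which gives the result after decreasing $c$.
\end{proof}

\subsection{Cyclotomic factors}

The Kolmogorov--Rogozin inequality \cite{Rog} implies that a sum of $N$ independent random integers, each with largest atom at most $1-\tau$, has largest atom $O((\tau N)^{-1/2})$.

\begin{lemma}\label{l:cyclotomic}
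If $K=\QQ$ then the probability that $f$ has a cyclotomic factor is $O_\tau(n^{-1/2})$.
\end{lemma}

\begin{proof}
We may assume $n$ is large. Let $\zeta$ be a primitive $m$-th root of unity. Its degree is at least $(m/2)^{1/2}$, so by Lemma~\ref{l:given}(1) all $m>(\log n)^3$ together contribute $O_\tau(1/n)$.

Let $m\le(\log n)^3$, and let $Z_r$ be the sum of the $a_j$ with $1\le j<n$ and $j\equiv r\bmod m$. Each $Z_r$ has largest atom $O_\tau((m/n)^{1/2})$. Given the coefficients not occurring in $Z_0$, the equation $f(\zeta)=0$ determines $Z_0$. This deals with $m\in\{1,2,3,4,6\}$.

For the other $m$ the number $\zeta+\zeta^{-1}$ is irrational. Given the coefficients occurring in neither $Z_0$ nor $Z_1$, the equation $f(\zeta)=0$ determines $2Z_0+(\zeta+\zeta^{-1})Z_1$, and hence both of the independent integers $Z_0$ and $Z_1$. Thus $\Prob(f(\zeta)=0)\ll_\tau m/n$, and the sum over these $m$ is $O_\tau((\log n)^6/n)$.
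\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:irred}]
For large $n$ we have $\|f\|\le(2n+1)^{1/2}n^{1/2-\eps}\le n^{1-\eps/2}$. Part (1) follows from Proposition~\ref{p:two-factors}, and part (2) from part (1) and Lemma~\ref{l:cyclotomic}.
\end{proof}

\section{The Galois group}

We now assume the hypotheses of Theorem~\ref{t:main} and use the notation of Section~\ref{s:anatomy}. We may assume $1<s\le2$. Since the $\ell^2$ norm is at most the $\ell^s$ norm, $\EE\|f\|^s\ll_\mu n$. Fix $\eps>0$ with $s(1-\eps)>1$. By Markov's inequality, Proposition~\ref{p:two-factors} and Lemma~\ref{l:cyclotomic}, with probability $1-o(1)$
\begin{equation}\label{eq:typical}
 f\text{ is irreducible}\quad\text{and}\quad\|f\|\le n^{1-\eps}.
\end{equation}
In this case $g$ is irreducible too, and the image of $\Gal(f)$ in $S_n$ is the transitive group $\Gal(g)$. Our next task is to show that $\Gal(g)$ is usually primitive.

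\subsection{Small blocks}

Here we show that a single Frobenius class is a class of derangements for the actions of $S_n$ on all partitions into small blocks. Arguments of this type for random permutations go back to {\L}uczak and Pyber \cite{LP}.

\begin{proposition}\label{p:small}
The probability that \eqref{eq:typical} holds and $\Gal(g)$ preserves a partition into blocks of some size $b$ with $2\le b\le b_0$ is $o(1)$.
\end{proposition}

\begin{proof}
Fix a good prime $p$. By Lemma~\ref{l:squares} with $m=0$ and Proposition~\ref{p:isolated}, with probability at least $1-1/(p-1)-o(1)$ the polynomial $g_p$ is square-free and there is a prime $\ell$ as in that proposition. By Dedekind's theorem, $\Gal(g)$ then contains an element $\pi$ whose cycle lengths are the degrees of the irreducible factors of $g_p$. Thus $\pi$ has an $\ell$-cycle and no other cycle with length in $\{\ell,2\ell,\dots,b_0\ell\}$.

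Suppose that $\pi$ preserves a partition into blocks of size $b$, where $2\le b\le b_0$. The blocks meeting the $\ell$-cycle are permuted cyclically, and their number divides $\ell$. As $\ell>b$, there are exactly $\ell$ of them. Their union has $b\ell>\ell$ points, so it contains a second cycle of $\pi$. The length of that cycle is a multiple of $\ell$ and is at most $b\ell$, a contradiction.

The probability in question is therefore at most $1/(p-1)+o(1)$, and $p$ may be taken arbitrarily large.
\end{proof}

\subsection{Large blocks}

If the blocks are large then $f$ is a norm from a number field of small degree, and we count such norms directly. This is where we need Theorem~\ref{t:count} to be uniform in $L$.

\begin{fact}[{\cite[Theorem~2]{Cou}, \cite{Sch}}]\label{f:fields}
Let $N_k(H)$ be the number of isomorphism classes of number fields $L$ of degree $k$ with $|\Delta_L|\le H$. There is an absolute constant $C$ such that
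\[
 N_k(H)\le k^{Ck(\log k)^3}H^{C(\log k)^3}\qquad(k\ge C,\ H\ge1).
\]
For every $k\ge2$ we have $N_k(H)\ll_kH^{(k+2)/4}$.
\end{fact}

\begin{proposition}\label{p:large}
The probability that \eqref{eq:typical} holds and $\Gal(g)$ preserves a partition into blocks of some size $b$ with $b_0<b<n$ is at most $e^{-\tau n+o(n)}$.
\end{proposition}

\begin{proof}
Each value of $f$ has probability at most $(1-\tau)^n$, so it is enough to show that there are $\exp(o(n))$ such polynomials. There are fewer than $n$ choices for $b$. Fix one, and let $k=n/b$, so that $2\le k<n/(\log n)^5$.

Let $\Gamma$ be a block and let $L$ be the fixed field of its stabilizer. Then $[L:\QQ]=k$, and
\[
 f=\prod_\sigma B^\sigma,\qquad\text{where }B=\prod_{\beta\in\Gamma}(X^2-\beta X+1)\in\OO_L[X].
\]
Isomorphic fields give rise to the same products, so it suffices to count the isomorphism classes of $L$ and, for each, the polynomials $B$.

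If $\alpha$ is a root of $B$ then $L\subset\QQ(\alpha)$, with relative degree $2n/k$. By the tower formula for discriminants and Mahler's inequality \cite{Mah},
\[
 |\Delta_L|^{2n/k}\le|\Delta_{\QQ(\alpha)}|\le|\operatorname{disc}f|\le(2n)^{2n}M(f)^{4n-2}\le(2n)^{6n}.
\]
Thus $|\Delta_L|\le(2n)^{3k}$. By Fact~\ref{f:fields} the number of possible $L$ is at most
\[
 \exp(O(k(\log n)^4))\le\exp(O(n/\log n)).
\]

Now fix $L$. The polynomial $B$ is monic of degree $d=2b$, and $\prod_\sigma M(B^\sigma)=M(f)\le T^k$ with $T=n^{(1-\eps)/k}$. If $k\le\log n$ then $d/T^2\ge n^\eps/\log n$, because $k\ge2$. If $k>\log n$ then $T\le e$ and $d/T^2\ge b_0/e^2$. In both cases $d/T^2\ge\log n$ for large $n$. Since $kd=2n$, Theorem~\ref{t:count} leaves at most $\exp(O(n/\log\log n))$ choices for $B$.
\end{proof}

\subsection{Finishing the proof}

We recall a standard source of transpositions.

\begin{lemma}\label{l:inertia}
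Let $P\in\ZZ[X]$ be monic and separable, let $p$ be a prime, and let $t\in\ZZ$. Suppose that $p^2\nmid P(t)$ and $P\equiv(X-t)^2w\bmod p$, where $w\in\FF_p[X]$ is square-free and $w(t)\ne0$. Then $\Gal(P)$ contains a transposition.
\end{lemma}

\begin{proof}
By Hensel's lemma, $P=P_1P_2$ with $P_1,P_2\in\ZZ_p[X]$ monic and reducing to $(X-t)^2$ and $w$. The quadratic $P_1(X+t)$ is Eisenstein, while $P_2$ splits over an unramified extension of $\QQ_p$. Hence the inertia group contains an element which exchanges the roots of $P_1$ and fixes those of $P_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
With probability $1-o(1)$, \eqref{eq:typical} holds, both conclusions of Proposition~\ref{p:ramified} hold, and $\Gal(g)$ is primitive (Propositions~\ref{p:small} and~\ref{p:large}). Assume all of this.

By Proposition~\ref{p:ramified}(1) and Lemma~\ref{l:inertia}, $\Gal(g)$ contains a transposition. A primitive group containing a transposition is symmetric, so $\Gal(f)$ maps onto $S_n$.

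Let $p$ be as in Proposition~\ref{p:ramified}(2). Modulo $p$ we have $f=\prod_\beta(X^2-\beta X+1)$, where $\beta$ runs over the $n$ distinct roots of $g_p$. One of these roots is $2$ and none is $-2$. So $f$ reduces to $(X-1)^2$ times a square-free polynomial not vanishing at $1$. Also $f(1)=g(2)$ is not divisible by $p^2$. By Lemma~\ref{l:inertia}, $\Gal(f)$ contains a transposition of the roots of $f$. It commutes with inversion, so it exchanges some root $\alpha$ with $\alpha^{-1}$. Its conjugates in $\Gal(f)$ generate the base group $C_2^n$. Therefore $\Gal(f)=C_2\wr S_n$.
\end{proof}

\end{document}
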